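\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\title[Special Lagrangian spheres and balanced metrics]{Special Lagrangian spheres and Chern-Ricci flat balanced metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\step}[1]{\smallskip\par $\bullet$ \emph{#1.}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\begin{abstract}
On a compact simply connected balanced threefold with a holomorphic volume form, we show that every integral 3-cycle with non-zero period is homologous to an embedded, rigid special Lagrangian 3-sphere for some Chern-Ricci flat balanced metric, in any given balanced class. This applies to the threefolds produced by conifold transitions. The proof includes a solution of the form-type Calabi-Yau equation on all compact balanced manifolds of dimension at least three.
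\end{abstract}

\maketitle

\section{Introduction}

Calabi-Yau threefolds of different topology can be linked by conifold transitions $Y\rightarrow\underline{Y}\rightsquigarrow X_t$, in which rational curves are contracted to nodes and the nodes are then smoothed \cite{Friedman,Reid}. The smoothing $X_t$ has a holomorphic volume form, but it need not be K\"ahler. Fu-Li-Yau \cite{FLY} proved that for small $t$ it carries a balanced metric, that is, a hermitian metric with $d\omega^2=0$. One would like to know which 3-cycles of such a threefold have special Lagrangian representatives.

For projective smoothings, Hein-Sun \cite{HeinSun} found special Lagrangian vanishing spheres. The non-K\"ahler problem was taken up by Collins-Gukov-Picard-Yau \cite{CGPY}. Their main theorem states that for small $t$ each vanishing cycle can be perturbed to a rigid special Lagrangian sphere for the Fu-Li-Yau metric (see \cite{Collins} for a survey). B.~Friedman \cite{BFriedman} has since shown that special Lagrangians are isolated for a generic hermitian metric. The existence statement of \cite{CGPY} concerns only vanishing cycles close to the singular limit. Moreover $|\Omega|_\omega$ is not known to be constant for the metric used there, so the cycles are only known to minimize a weighted volume.

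We treat all homology classes on all balanced Calabi-Yau threefolds, and we obtain metrics with $|\Omega|_\omega$ constant.

\begin{thm}\label{thm:main}
Let $X$ be a compact connected complex threefold with a holomorphic volume form $\Omega$ and a balanced metric $\omega_0$. Let $\gamma\in H_3(X,\Z)$ satisfy $\int_\gamma\Omega\neq0$, and let $\hat\theta=\arg\int_\gamma\Omega$. There are a closed connected embedded submanifold $L$ with $[L]=\gamma$ and a hermitian metric $\omega$ with $\omega^2=\omega_0^2+\ddb\psi$ such that
\[
\omega|_L=0,\qquad ({\rm Im}\,e^{-i\hat\theta}\Omega)|_L=0,\qquad d\omega^2=0,\qquad |\Omega|_\omega={\rm const}.
\]
The metric $\omega$ is K\"ahler Ricci-flat near $L$.

If $X$ is simply connected, then $L$ can be taken diffeomorphic to any prescribed closed connected oriented 3-manifold. In particular, $\gamma$ is represented by a rigid special Lagrangian 3-sphere.
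\end{thm}

The cycle $L$ is calibrated, so it has least volume in its class. The hypothesis $\int_\gamma\Omega\neq0$ is necessary, since $e^{-i\hat\theta}\Omega$ is a volume form on a special Lagrangian. The metric has to depend on $\gamma$ when $b_3(X)>2$ (Remark \ref{rk:support}). The theorem applies, for example, to the complex structures on connected sums of copies of $S^3\times S^3$ considered in \cite{FLY}. It makes no claim about the K\"ahler Ricci-flat metrics of a K\"ahler $X$.

For a conifold transition we can use the vanishing cycles themselves, all at once. Near a node we identify $X_t$ with $V_t=\{\sum z_j^2=t\}\subset\C^4$. We write $\omega_{co,t}$ for the Candelas-de la Ossa metric \cite{CdlO} on $V_t$, and $L_t=\{\|z\|^2=|t|\}$ for the vanishing cycle.

\begin{thm}\label{thm:conifold}
Let $Y\rightarrow\underline{Y}\rightsquigarrow X_t$ be a conifold transition of a compact simply connected K\"ahler Calabi-Yau threefold. The coordinates at the nodes can be chosen so that, for all small $t\neq0$, the vanishing cycles are simultaneously rigid special Lagrangian spheres for each of the following balanced metrics in the class of the Fu-Li-Yau metric $\omega_t$:
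\begin{itemize}
\item[(a)] a metric which equals $\omega_t$ outside the sets $\{\|z\|^2\leq3|t|\}$ and satisfies the same estimates \eqref{eq:FLY} as $\omega_t$;
\item[(b)] a Chern-Ricci flat metric.
\end{itemize}
Near each vanishing cycle, both metrics are constant multiples of $\omega_{co,t}$.
\end{thm}

Part (a) also addresses a gap in the proof given in the arXiv version of \cite{CGPY}. When $d\omega\neq0$, the special Lagrangian system is overdetermined. The argument of \cite[\S5]{CGPY} applies $(d+d^\dagger)^{-1}$ to a 2-form which need not be closed, and the result has a 3-form component $\varrho$ besides the 1-form that moves the cycle. This leads to $\omega|_L=d^\dagger\varrho$, a perturbed equation of the kind studied in \cite{BFriedman}, rather than to $\omega|_L=0$. Estimates on the metric cannot remove $\varrho$: by Proposition \ref{prop:generic}, every balanced metric is a smooth limit of balanced metrics with no special Lagrangians at all. We do not know whether the statement of \cite{CGPY} holds for the unmodified metric $\omega_t$, and we do not use it.

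The Chern-Ricci flat metrics come from a relative version of the following result.

\begin{thm}\label{thm:CY}
Let $(X,\omega_0)$ be a compact balanced manifold of dimension $n\geq3$, and let $\mu$ be a smooth volume form with $\mu<\omega_0^n$. There is a balanced metric $\omega$ with $\omega^{n-1}=\omega_0^{n-1}+\ddb\psi$ and $\omega^n=\mu$.
\end{thm}

Thus any volume form can be prescribed up to a constant factor. This is the form-type Calabi-Yau equation of Fu-Wang-Wu \cite{FWW}, whose solvability is conjectured in \cite{Tosatti}. It was solved on K\"ahler manifolds in \cite{TW} and on astheno-K\"ahler manifolds in \cite{STW}. Chern-Ricci flat balanced metrics on small resolutions were constructed in \cite{GS}. The closest work is that of Wang \cite{Wang}, who localizes an example of \cite{FWW} to make $\omega^n$ arbitrarily small on any $X$, and determines the possible constant factors when $X$ is K\"ahler. The leading term of our approximate solution is the oscillation of \cite[Lemma 3.3]{Wang}. What we add is its correction to an exact solution without a K\"ahler metric, and with control of the support. For the latter we use exponential weights in the manner of Corvino \cite{Corvino}.

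The other half of the proof of Theorem \ref{thm:main} involves no metric: we look for $L$ on which $\Omega$ has constant phase. These are the special totally real submanifolds of \cite{Borrelli,LP}. The main idea is to concentrate the error in the phase into small charges, carry the charges across $X$ by complexified rotations, and cancel them in pairs through necks. The local models for the necks and for our surgeries come from the $SO(3)$- and $T^2$-invariant examples of Harvey-Lawson \cite{HL}; see \cite{Joyce} for their role in changing the topology of special Lagrangians.

Section \ref{sec:generic} contains definitions and the non-existence result. In Section \ref{sec:metric} we construct the metrics, and in Section \ref{sec:phase} the cycles of constant phase. In Section \ref{sec:spheres} we prescribe their topology and prove Theorem \ref{thm:main}. Section \ref{sec:conifold} returns to conifold transitions.

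\section{Special Lagrangians for generic balanced metrics}\label{sec:generic}

\subsection{Definitions}
Let $X$ be a compact connected complex manifold of dimension $n$. A positive $(n-1,n-1)$-form is $\omega^{n-1}$ for a unique hermitian metric $\omega$ \cite{Michelsohn}, and $\omega$ is balanced if this form is closed. Two metrics are \emph{in the same class} if their $(n-1)$st powers differ by $\ddb\psi$ with $\psi$ smooth and real. Given a holomorphic volume form $\Omega$, a metric is Chern-Ricci flat exactly when $|\Omega|_\omega$ is constant.

Except in \S\S\ref{sec:setup}--\ref{sec:contraction}, we take $n=3$. A map $f:L\to X$ from an oriented 3-manifold is \emph{totally real} if $f^*\Omega$ has no zeros. Equivalently, $df$ extends to a complex isomorphism $TL\otimes\C\to f^*TX$. We call $f$ \emph{positive} if $f^*\Omega$ is real and positive. A submanifold is special Lagrangian if $\omega|_L=0$ and it is positive for $e^{-i\hat\theta}\Omega$, with $\hat\theta$ constant \cite{HL}. Suppose $L$ is a closed special Lagrangian and $\omega$ is K\"ahler Ricci-flat near $L$. Then by McLean's theorem \cite{McLean} its deformations form a manifold of dimension $b_1(L)$, so a sphere is rigid.

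\begin{rk}\label{rk:support}
For a fixed metric, closed special Lagrangians satisfy $\|[L]\|\leq C\,{\rm Vol}(L)\leq C'|\int_L\Omega|$. If $b_3(X)>2$, the kernel of the period map $H_3(X,\R)\to\C$ is a non-zero proper subspace. Integral classes whose directions are close to the kernel violate the inequality. So no single metric works for all classes with non-zero period.
\end{rk}

\subsection{Non-existence}

\begin{prop}\label{prop:generic}
Every balanced metric $\omega$ on $(X,\Omega)$ is a $C^\infty$ limit of metrics in its class which admit no special Lagrangian submanifold, even locally.
\end{prop}

\begin{proof}
Choose a finite-dimensional space $W$ of real $(1,1)$-forms which surjects onto 11-jets at each point. For small $\psi\in W$ let $\omega_\psi^2=\omega^2+\ddb\psi$. The 10-jets of totally real 3-dimensional submanifolds form a manifold $\mathcal J$ of dimension $3+3\binom{13}{3}=861$. In local graph coordinates, send a point of $\mathcal J\times W$ to the 9-jet of $\arg\Omega|_L$ modulo constants, together with the 9-jet of $\omega_\psi|_L$. The target has dimension $4\binom{12}{3}-1=879$.

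This map is a submersion. Moving $L$ along $Jv$, with $v$ tangent to $L$, varies the phase by the divergence of $v$, which is locally arbitrary. Varying $\psi$ does not affect the phase. If $d$ is the distance to $L$ and $\tau$ is a real $(1,1)$-form, then $\ddb(d^2\tau)=\ddb d^2\wedge\tau$ along $L$, and $\ddb d^2>0$ there. The wedge product with a positive $(1,1)$-form is an isomorphism $\Lambda^{1,1}\to\Lambda^{2,2}$, so the variation of $\omega_\psi$ along $L$ is arbitrary. Its restriction to the totally real $L$ is then an arbitrary 2-form.

By parametric transversality and $861<879$, the map has no zero on $\mathcal J\times\{\psi\}$ for almost every small $\psi$.
\end{proof}

\section{Chern-Ricci flat balanced metrics}\label{sec:metric}

\subsection{Setup and notation}\label{sec:setup}
Let $n\geq3$. Suppose $L\subset X$ is a closed real analytic totally real submanifold of dimension $n$, and $\rho$ is a function near $L$ with
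\begin{equation}\label{eq:rho}
\ddb\rho>0,\qquad \rho=d\rho=0\ \text{ at the points of }L.
\end{equation}
Then $\rho$ is comparable to the squared distance to $L$, and $(\ddb\rho)|_L=0$. For small $c$ the \emph{tube} $U_c=\{\rho<c\}$ is a Stein tubular neighborhood of $L$ with connected complement.

Let $a\geq0$ be a continuous function on $X$, let $O=\{a>0\}$, and let $d$ be the distance to $X\setminus O$ (with $d=1$ if $O=X$). A smooth function on $O$ or $O\times S^1$ is \emph{tempered} if each of its derivatives is $O(d^{-k})$ for some $k$. We call $a$ \emph{admissible} if $\log a$ is tempered and $a=O(d^k)$ for every $k$. Smooth positive functions are admissible, as are products and square roots of admissible functions. So is a function which is smooth and positive on a smoothly bounded set $\{s>0\}$, vanishes elsewhere, and near the boundary is $s^{-k}e^{-1/s}$ times a smooth positive function.

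\begin{thm}\label{thm:relative}
Let $\omega$ be a hermitian metric and let $h$ be admissible. The class of $\omega$ contains a metric $\tilde\omega$ with $\tilde\omega^n=e^{-h}\omega^n$. If $\omega=\ddb\rho$ and $h=0$ on a tube $U_c$, then we can take $\tilde\omega=\omega$ on a smaller tube.
\end{thm}

Theorem \ref{thm:CY} is the case $h=\log(\omega_0^n/\mu)>0$.

Take a finite partition of unity by admissible functions $\chi_j$ supported in coordinate balls, and define $a_j\geq0$ by $1-a_j^2=e^{-(n-1)\chi_jh}$. Each $a_j$ is admissible. Treating one $j$ at a time, it suffices to solve
\begin{equation}\label{eq:onestep}
\tilde\omega^n=(1-a^2)^{1/(n-1)}\omega^n,\qquad \tilde\omega=\omega\ \text{ on }U_{c/2},
\end{equation}
in the class of $\omega$. Here $a<1$ is admissible, not identically zero, supported in a coordinate ball, and zero on $U_c$. If there is no tube, we read $U_c=\emptyset$.

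\subsection{Approximate solution}
On the ball put $\phi={\rm Re}\,z_n$ and $\kappa=i\partial\phi\wedge\bar\partial\phi$. Choose an $\omega$-unitary coframe whose last member is a multiple of $\partial\phi$. It identifies real $(1,1)$-forms and real $(n-1,n-1)$-forms with hermitian matrices, so that $\omega$ and $\omega^{n-1}$ correspond to $I$ and the wedge product to $\frac1n{\rm tr}(AB)\,\omega^n$. The root of a positive $(n-1,n-1)$-form $A$ is $(\det A)^{1/(n-1)}A^{-1}$, and its volume form is $(\det A)^{1/(n-1)}\omega^n$. The forms $\kappa\wedge\tau$ are the matrices whose last row and column vanish. Since $n\geq3$, they include
\[
\sigma(\theta)=\begin{pmatrix}\cos\theta&\sin\theta\\ \sin\theta&-\cos\theta\end{pmatrix}\oplus0,\qquad \Pi=\sigma^2 .
\]
Note that $\det(I+p\Pi+q\sigma)=(1+p)^2-q^2$.

Let $\I$ be the space of products of $a$ with tempered functions of $(x,\theta)\in O\times S^1$. It is stable under differentiation, and its members extend by zero to smooth functions. We write $\langle\cdot\rangle$ for the mean in $\theta$.

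\begin{lem}\label{lem:approx}
For each $k$ there is a form $B(x,\theta,\epsilon)$, polynomial in $\epsilon$ with coefficients in $\I$, such that $B(x,\phi/\epsilon,\epsilon)$ is $\ddb$-exact on $X$ and
\[
B|_{\epsilon=0}=a\sigma,\qquad \det(I+B)\equiv1-a^2\pmod{\epsilon^k}.
\]
\end{lem}

\begin{proof}
For an $(n-2,n-2)$-form $\tau(x,\theta)$, the form $\ddb(\epsilon^2\tau(x,\phi/\epsilon))$ is the value at $\theta=\phi/\epsilon$ of
\begin{equation}\label{eq:twoscale}
\mathcal D\tau=\kappa\wedge\tau_{\theta\theta}+\epsilon D_1\tau_\theta+\epsilon^2D_2\tau,
\end{equation}
where $D_1,D_2$ are differential operators in $x$. We take $B=\sum_{j<k}\epsilon^j\mathcal D\tau_j$, where $\tau_j$ has coefficients in $\I$ and $\langle\tau_j\rangle=0$. We start with $\kappa\wedge(\tau_0)_{\theta\theta}=a\sigma$.

Suppose the congruence holds modulo $\epsilon^j$, and let $E\in\I$ be the coefficient of $\epsilon^j$. Since $\langle B\rangle=0$, only terms of degree at least two in $B$ contribute to $\langle E\rangle$. Hence $\langle E\rangle\in a\I$, and
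\[
p=\tfrac12(\langle E\rangle-E),\qquad q=\langle E\rangle/2a
\]
belong to $\I$. As $p\Pi+q\sigma$ has mean zero, we can solve $\kappa\wedge(\tau_j)_{\theta\theta}=p\Pi+q\sigma$. This changes the coefficient of $\epsilon^j$ by $2p-2aq=-E$.
\end{proof}

Fix $k=2n+9$, and for large $N$ define $\omega_N^{n-1}=\omega^{n-1}+B(x,N\phi,1/N)$. These metrics lie in the class of $\omega$, are uniformly equivalent to $\omega$, and equal $\omega$ outside $O$. Constants in the next two subsections are independent of $N$.

\subsection{Inverting the linearization}
Let $X'=X\setminus\overline{U_{c/2}}$. Let $s$ be a smooth positive function on $X'$ which equals $\rho-c/2$ near $\partial X'$, and put $w=e^{-1/s}$. The linearized operator is a multiple of $\psi\mapsto\omega_N\wedge\ddb\psi$, with adjoint
\[
P_Nf=\ddb(f\omega_N).
\]
Norms, integrals and the Hodge star $\star$ refer to $\omega$.

\begin{lem}\label{lem:poincare}
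For large $N$ and all $f\in C_c^\infty(X')$, we have $\int wf^2\leq C\int w|P_Nf|^2$.
\end{lem}

\begin{proof}
We prove a boundary estimate and an interior estimate, and then argue by compactness.

\step{Boundary estimate} We claim that for a fixed compact $K\subset X'$,
\begin{equation}\label{eq:boundary}
\int wf^2\leq C\int w|P_Nf|^2+C\int_Kf^2 .
\end{equation}
On $U_c$ we have $P_Nf=\ddb f\wedge\omega$, which bounds $|\ddb f|$ because $n\geq3$. In coordinates near a point of $\partial X'$, consider the discs $\varphi_x(\zeta)=x+\delta\zeta u(x)+\delta^2\zeta^2u'(x)$, $|\zeta|\leq1$. Here $u(x)$ is a unit vector in $\ker\partial\rho_x$, and $u'(x)$ is chosen to cancel the $\zeta^2$ term of $\rho\circ\varphi_x$. For small $\delta$, strict plurisubharmonicity gives $\rho(\varphi_x(\zeta))\geq\rho(x)+c'|\zeta|^2$, and $x\mapsto\varphi_x(\zeta)$ is $C^1$-close to the identity. By Green's formula and $w(x)\leq w(\varphi_x(\zeta))$,
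\[
(wf^2)(x)\leq C\int_{|\zeta|=1}f^2\circ\varphi_x+C\int_{|\zeta|\leq1}(w|\ddb f|^2)\circ\varphi_x .
\]
The boundary circles stay in a compact subset of $X'$. Integrating in $x$ gives \eqref{eq:boundary}.

\step{Interior estimate} We claim that for $0\leq\chi\in C_c^\infty(X')$,
\begin{equation}\label{eq:interior}
\int\chi^2|df|^2\leq C_\chi\int_{{\rm supp}\,\chi}(f^2+|P_Nf|^2).
\end{equation}
Let $\Theta_N=\omega_N\wedge\omega^{n-2}$, and let $\mathcal E$ denote terms bounded by $C\int_{{\rm supp}\,\chi}(\chi|f||df|+f^2)$. Integrating by parts,
\begin{align*}
\int\chi^2fP_Nf\wedge\omega^{n-2}&=\int\chi^2f\,\ddb f\wedge\Theta_N+\mathcal E\\
&=-\int\chi^2\,i\partial f\wedge\bar\partial f\wedge\Theta_N+\frac12\int\chi^2f^2\,\ddb\Theta_N+\mathcal E .
\end{align*}
Write $\Theta_N=\Theta(x,N\phi,1/N)$ with $\Theta$ smooth. The form $\kappa\wedge\Theta(x,\theta,0)$ is independent of $\theta$, because the upper $(n-1)\times(n-1)$ block of $(I+a\sigma)^{-1}$ has trace $2/(1-a^2)+n-3$. Expanding as in \eqref{eq:twoscale}, the term of order $N^2$ in $\ddb\Theta_N$ therefore vanishes, and
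\[
\ddb\Theta_N=N\,d\phi\wedge\beta_\theta(x,N\phi)+O(1)=d\big(\beta(x,N\phi)\big)+O(1)
\]
for a smooth form $\beta(x,\theta)$. One more integration by parts shows that $\int\chi^2f^2\,\ddb\Theta_N$ is of type $\mathcal E$. This proves \eqref{eq:interior}.

\step{Compactness} Suppose $\int wf_N^2=1$ and $\int w|P_Nf_N|^2\to0$ along a sequence $N\to\infty$. By \eqref{eq:interior}, a subsequence converges in $L^2_{loc}$ to some $f$. By \eqref{eq:boundary}, $f\not\equiv0$. For any bounded sequence of forms $\psi_N$ supported in a fixed compact subset of $X'$,
\[
\int f_N\,\omega_N\wedge\ddb\psi_N=\int P_Nf_N\wedge\psi_N\to0 .
\]
Taking $\psi_N$ fixed gives $\ddb(f\bar\omega)=0$, where the smooth metric $\bar\omega$ is the weak limit of $\omega_N$. Thus $f$ solves the scalar elliptic equation $\ddb(f\bar\omega)\wedge\omega^{n-2}=0$.

Next take $\psi_N=N^{-2}b(x)\tau(x,N\phi)$, where $b\in C_c^\infty(O)$ and $\kappa\wedge\tau_{\theta\theta}=\sigma$. Then $\ddb\psi_N=b\sigma+O(1/N)$. Since ${\rm tr}((I+a\sigma)^{-1}\sigma)=-2a/(1-a^2)$, we find that $f=0$ on $O$. Unique continuation on the connected set $X'$ gives $f\equiv0$, a contradiction.
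\end{proof}

\subsection{Contraction mapping}\label{sec:contraction}
For $x\in X'$ let $B_x$ be the ball of radius $r_x=s(x)^2/N$. Let $|\cdot|_{k,x}$ be the $C^{k,1/2}$ norm of the coefficients of a tensor, after $B_x$ is rescaled to unit size. The quantities $w/w(x)$ and $\omega_N$ are uniformly bounded in each of these norms. Define
\[
\|E\|=\sup_{x\in X'}w(x)^{-3/4}|E|_{0,x}.
\]
Then $\int E^2/w\leq C\|E\|^2$. Apply the Riesz theorem in the completion of $C_c^\infty(X')$ for the norm $(\int w|P_Nf|^2)^{1/2}$. By Lemma \ref{lem:poincare} we obtain $f$, depending linearly on $E$, with $\int wf^2\leq C\|E\|^2$ and
\[
\omega_N\wedge\Xi_E=E\,\omega^n,\qquad \Xi_E:=\ddb(w\star P_Nf).
\]
This is a fourth order equation for $f$. After multiplication by $r_x^4/w(x)$, it is uniformly elliptic with uniformly smooth coefficients on the rescaled ball $2B_x$. Interior estimates give $|f|_{4,x}\leq Cr_x^{-n}w(x)^{-1/2}\|E\|$. Hence
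\begin{equation}\label{eq:Xi}
|\Xi_E|_{0,x}\leq C\,w(x)r_x^{-4}|f|_{4,x}\leq CN^{n+4}w(x)^{3/8}\|E\|,
\end{equation}
where a factor $w^{1/8}$ has absorbed the negative powers of $s$.

For $\tilde\omega^{n-1}=\omega_N^{n-1}+\Xi_E$, equation \eqref{eq:onestep} takes the form
\[
E=E_0-\Q(\Xi_E).
\]
Here $\Q$ is a pointwise expression vanishing to second order. By Lemma \ref{lem:approx}, $E_0$ is supported in $\overline O\subset X'$ and $\|E_0\|\leq CN^{-2n-9}$. By \eqref{eq:Xi}, on the ball $\|E\|\leq2\|E_0\|$ we have
\[
\|\Q(\Xi_E)-\Q(\Xi_{E'})\|\leq CN^{2n+8}\|E_0\|\,\|E-E'\|\leq CN^{-1}\|E-E'\|.
\]
So there is a fixed point for large $N$, and $\tilde\omega$ is positive. We now fix $N$.

The function $f\in C^{4,1/2}_{loc}$ solves a nonlinear elliptic equation, so it is smooth. Near $\partial X'$ we have $E_0=0$. There $\tilde f=w(x)r_x^{-4}f$ solves, on the rescaled $B_x$, a uniformly elliptic equation with uniformly smooth coefficients of which $0$ is also a solution. By Schauder estimates and \eqref{eq:Xi}, each derivative of $\tilde f$ at the center is $O(w(x)^{3/8})$. Thus $w\star P_Nf$ vanishes to infinite order at $\partial X'$ and extends smoothly by zero. This solves \eqref{eq:onestep} and proves Theorem \ref{thm:relative}. \qed

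\subsection{Gluing near a cycle}
We return to $n=3$. The first step below adapts the cutoff method of \cite{FLY} from holomorphic curves to totally real submanifolds.

\begin{prop}\label{prop:glue}
Let $\omega_0$ be a balanced metric on $(X,\Omega)$. Let $L$ and $\rho$ be as in \eqref{eq:rho}, and suppose $\Omega$ has constant norm for $\omega_L=\ddb\rho$. Then the class of $\omega_0$ contains a Chern-Ricci flat metric which is a constant multiple of $\omega_L$ near $L$.
\end{prop}

\begin{proof}
We first make the metric K\"ahler near $L$, and then correct its volume form.

\step{A K\"ahler germ} A tube is Stein and has $H^4=0$, so $\omega_0^2=\ddb\psi$ on it. We may assume that $\psi$ vanishes at the points of $L$. Indeed, since $L$ is totally real, there is a $(2,0)$-form $\beta$ along $L$ such that $\psi+\beta+\bar\beta$ restricts to zero on $TL$. This 2-form agrees at the points of $L$ with $d\alpha$ for a real 1-form $\alpha$. We replace $\psi$ by $\psi-(d\alpha)^{1,1}$, which has the same $\ddb$.

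Let $|\partial\rho|^2$ be the non-zero eigenvalue of $i\partial\rho\wedge\bar\partial\rho$ relative to $\omega_L$. In holomorphic coordinates $x+iy$ with $L=\{y=0\}$ we have $\rho=2\sum g_{jk}(x)y_jy_k+O(|y|^3)$. It follows that $|\partial\rho|^2\leq2\rho(1+C_0\sqrt\rho)$. Fix a small $c$ with $C_0\sqrt c<1$, and a cutoff $\chi$ equal to $1$ on $[0,\frac12]$ and to $0$ near $[1,\infty)$. For $\delta\ll c$ define $G$ on $[0,c]$ by
\[
\frac{G''}{G'}=-\big(1-\chi(\rho/2\delta)\big)\frac{1-C_0\sqrt\rho}{\rho},\qquad G(c)=0,\quad G'(c)=1 .
\]
The eigenvalues of $\ddb G(\rho)$ are $G'$, $G'$ and $G'+G''|\partial\rho|^2$. The sum of any two is non-negative, so $\ddb G(\rho)\wedge\omega_L\geq0$. On $[2\delta,c]$ the function $G$ is independent of $\delta$. On $[0,\delta]$ we have $G'=G'(0)\geq C^{-1}\delta^{-1}$. Set
\[
\Phi=\omega_0^2+\ddb\big(\epsilon\chi(\rho/c)G(\rho)\,\omega_L-\chi(\rho/\delta)\psi\big).
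\]
For a small $\epsilon$ independent of $\delta$, this form is positive outside $U_\delta$. On $U_\delta$ it equals $\epsilon G'(0)\omega_L^2+O(\delta^{-1/2})$, because $\psi=O(\sqrt\rho)$. So it is positive everywhere for small $\delta$. On $U_{\delta/2}$ it equals $\epsilon G'(0)\omega_L^2$.

\step{The volume form} After rescaling $\rho$ and shrinking $c$, the root $\omega_1$ of $\Phi$ equals $\ddb\rho$ on $U_{3c}$. Let $\mu$ be the constant multiple of $i\Omega\wedge\bar\Omega$ which equals $\omega_1^3$ there. Choose $0<\lambda<1$ with $\omega_1^3>\lambda^3\mu$ on $X$. Choose a convex function $H$ with $H'=\lambda$ on $[0,c]$, $H'=\lambda+e^{-1/(\rho-c)}$ just above $c$, and $H(\rho)=\rho$ for $\rho\geq2c$.

Put $u=H(\rho)-\rho$ and $\omega_2=\omega_1+\ddb u$. This metric is in the class of $\omega_1$, since $\omega_2^2-\omega_1^2=\ddb(u(\omega_1+\omega_2))$. On $U_{3c}$,
\[
\omega_2^3=(H')^2(H'+H''|\partial\rho|^2)\mu .
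\]
So $h=\log(\omega_2^3/\lambda^3\mu)$ vanishes on $\overline{U_c}$, is positive elsewhere, and is admissible. Apply Theorem \ref{thm:relative} to $\omega_2$ and $h$.
\end{proof}

\section{Cycles of constant phase}\label{sec:phase}

In this section and the next we rotate $\Omega$ so that $\int_\gamma\Omega>0$. We will prove the following result, which does not require $X$ to be balanced.

\begin{thm}\label{thm:positive}
The class $\gamma$ is represented by a positive embedding of a closed connected 3-manifold.
\end{thm}

A $C^0$-small deformation of a given cycle will not do in general, since it preserves $\int_LF\Omega$ for functions $F$ holomorphic near $L$. Our construction sends parts of the cycle across all of $X$.

We write $dz$ and $dx$ for the standard volume forms of $\C^3$ and $\R^3$, and $B_r$ for balls in $\R^3$ about the origin. A holomorphic chart is \emph{unimodular} if $\Omega=dz$ in it.

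\subsection{Local corrections}
Let $f:L\to X$ be totally real, and fix Riemannian metrics on $L$ and $X$. For a complex vector field $v$ on $L$, put $f_v=\exp_f(df(v))$. We write $\|v\|_1$ for the $C^{1,1/2}$ norm of $v$. For a complex 3-form $e$, we write $\|e\|_0$ for the $C^{0,1/2}$ norm of $e/f^*\Omega$.

\begin{lem}\label{lem:correct}
Let $A\subset L$ be a compact connected Lipschitz domain. Let $e$ be a smooth 3-form supported in $A$ with $\int e=0$, and let $v$ be smooth. If $\|v\|_1$ and $\|e\|_0$ are small on a neighborhood of $A$, there is a smooth $v'$ supported in $A$ with
\[
f_{v+v'}^*\Omega=f_v^*\Omega+e,\qquad \|v'\|_1\leq C\|e\|_0 .
\]
\end{lem}

\begin{proof}
Since $\Omega$ is closed and complex linear,
\[
f_v^*\Omega=f^*\Omega+d(\iota_vf^*\Omega)+\Q(v),
\]
where $\Q$ is a smooth function of the 1-jet of $v$ which vanishes to second order.

We use Bogovski\u{\i}'s operator \cite{CM}. On a domain which is star-shaped with respect to a ball, it is a pseudodifferential operator $\mathcal B$ of order $-1$ which preserves support in the closed domain. It satisfies $d\mathcal BE=E-(\int E)b$ for 3-forms $E$, where $b$ is a fixed bump form. By a partition of unity, and since differences of bump forms of integral one have primitives supported in $A$, such an operator exists on $A$. Define $R$ by $\iota_{RE}f^*\Omega=\mathcal BE$. The map
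\[
E\mapsto e-\Q(v+RE)+\Q(v)
\]
preserves the forms supported in $A$ with integral zero, by Stokes' theorem. It is a contraction of the ball $\|E\|_0\leq2\|e\|_0$. We take $v'=RE$ for the fixed point $E$.

The iterates $E_m$ starting from $0$ are smooth. If $Z$ is a product of $k$ vector fields, commuting $Z$ with $R$ gives $\|ZE_{m+1}\|_0\leq\frac12\|ZE_m\|_0+C_k$. Here $C_k$ depends only on the data and on a bound for the $E_m$ in $C^{k-1,1/2}$. By induction the iterates are bounded in every $C^k$, so $E$ is smooth.
\end{proof}

\begin{rk}\label{rk:uniform}
We will also use the lemma at small scales. Multiply the metric of $L$ by $\epsilon^{-2}$, and suppose $A$ is a fixed model domain in a chart which becomes isometric as $\epsilon\to0$. In this chart $f_v^*\Omega/f^*\Omega$ converges smoothly, as a function of the 1-jet of $v$, to $\det(I+Dv)$. So for small $\epsilon$ the constants in the rescaled norms depend only on the model domain. Given many such domains with bounded overlap, and forms $e_j$ of integral zero supported in them, we can apply the lemma successively. This adds $\sum e_j$ to $f_v^*\Omega$ and changes $v$ by at most $C\max\|e_j\|_0$.
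\end{rk}

\begin{rk}\label{rk:general}
Positive maps can be put in general position. Let $B'\Subset B$ be balls in $L$ with $f(\overline B)$ in a unimodular chart, and let $b\in\C^3$ be small. By a cutoff and Lemma \ref{lem:correct} on $\overline B\setminus B'$, there is a $C^1$-close positive map which equals $f+b$ on $B'$ and $f$ outside $B$. By Sard's theorem, finitely many such translations give an immersion with only transverse double points. In the same way we can push a compact part of $L$ off a compact surface in $X$.
\end{rk}

A \emph{shell} is the region between two nested ellipsoids in $\R^3$. Let $g$ be a map from a shell to $\C^3$ with $g^*dz=dx$. Its \emph{charge} is $\frac3{4\pi}\int(\tilde g^*dz-dx)$, where $\tilde g$ is any extension of $g$ over the inner ellipsoid. The model of charge $q\in\C$ is
\[
M_q(x)=(1+q|x|^{-3})^{1/3}x .
\]
It satisfies $M_q^*dz=dx$ and is $SO(3)$-equivariant. If $q\notin\R$, it is defined on all of $\R^3\setminus\{0\}$.

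\begin{lem}\label{lem:interpolate}
Fix a shell. Let $g_0,g_1$ be smooth maps from it to $\C^3$ with $g_j^*dz=dx$ and with equal charges, both $C^{1,1/2}$-close to the inclusion. Then there is a smooth $g$, close to the inclusion, with $g^*dz=dx$, which equals $g_0$ near the outer boundary and $g_1$ near the inner boundary.
\end{lem}

\begin{proof}
Interpolate by a cutoff. The error has integral zero since the charges agree. Remove it by Lemma \ref{lem:correct} on a slightly smaller shell.
\end{proof}

\subsection{Transporting a charge}
Fix finitely many unimodular charts onto balls, whose half-size balls cover $X$. A \emph{frame} is an invertible affine map $\Psi(z)=a+Pz$ into one of these charts, with $a$ in the half-size ball. Its \emph{mass} is $m=\det P$ and its \emph{distortion} is $\|P\|/|m|^{1/3}$.

Let $\Psi,\Psi'$ be frames of mass $m$. A \emph{passage} from $\Psi$ to $\Psi'$, of charge $q$ and ratio $\eta$, is a smooth map $g:\{\eta\leq|x|\leq1\}\to X$ with
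\[
g^*\Omega=m\,dx,\qquad g=\Psi\circ M_q\ \text{ near }|x|=1,\qquad g=\Psi'\circ M_q\ \text{ near }|x|=\eta .
\]
We also require that capping off its ends inside the charts of $\Psi$ and $\Psi'$ gives a null-homologous cycle. This is automatic for a passage contained in one chart, and it is preserved under concatenation.

\begin{lem}\label{lem:passage}
There are $\eta,q_0>0$, depending only on $(X,\Omega)$ and the charts, with the following property. For every $K$ there is $m_0>0$ such that any two frames of the same mass $|m|<m_0$ and distortion at most $K$ are joined by a passage of ratio $\eta$, for every charge $|q|<q_0$.
\end{lem}

It is essential that $q_0$ is independent of $K$ and $m$.

\begin{proof}
Passages can be rescaled and concatenated, because $M_q(\eta x)=\eta M_{q/\eta^3}(x)$. So it suffices to join the frames by a bounded number of steps, each with a uniform ratio and a uniform range of charges.

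\step{Twists} Let $S$ be a real affine map of determinant one. Suppose there are ellipsoids $D_1\Subset D_2\Subset D_3\Subset B_1$ of the form $S(B_r)$, with $0\in D_1$. Let $V$ generate the circle group $H=S\,SO(2)\,S^{-1}$, and let $R_\tau$, $\tau\in\C$, be its complexified flow on $\C^3$.

For small $q$, two applications of Lemma \ref{lem:interpolate} give a map $g_0$ with $g_0^*dz=dx$ which equals $M_q$ near $\partial B_1$ and in $D_1$, and equals the $H$-equivariant map $SM_qS^{-1}$ on $D_3\setminus D_2$. Let $\chi$ be an $H$-invariant cutoff equal to $1$ on $D_2$ and to $0$ outside $D_3$. Put
\[
g(x)=R_{\tau\chi(x)}\big(g_0(x)\big).
\]
By equivariance, $dg=dR_{\tau\chi}\circ dg_0\circ(I+\tau V\otimes d\chi)$. The last factor has determinant $1+\tau V\chi=1$, so $g^*dz=dx$. Thus $g$ is a passage in $\C^3$ from the identity to $R_\tau$. Its ratio and its range of charges depend on $S$ but not on $\tau$.

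\step{Linear maps} The complexifications of the conjugates of $SO(2)$ in $SL(3,\R)$ generate $SL(3,\C)$, since their Lie algebras span an ideal. A group generated by connected algebraic subgroups is a product of finitely many of them \cite[\S7.5]{Humphreys}. So $SL(3,\C)=H_1^\C\cdots H_k^\C$ for a fixed list. The product map is a submersion somewhere, so the image of some bounded set of parameters has interior. After doubling the list, every element therefore has a neighborhood which can be factored with bounded parameters.

Hence $2k$ twists give a passage from the identity to any $T\in SL(3,\C)$, with bounded image when $T$ is bounded. Composing with $\Psi$, we pass from $\Psi$ to $\Psi T$ inside one chart, once $m$ is small.

\step{Translations} Let $p=(\frac1{10},0,0)$. Twist about the $x_3$-direction through $p$ with $\tau=iy$, $y\geq0$, and then about the $x_3$-axis with $\tau=-iy$. The result is a passage from the identity to the translation by
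\[
b=\tfrac1{10}(1-\cosh y,\,-i\sinh y,\,0).
\]
Its image lies within distance $Ce^y\leq C'(1+|b|)$ of the origin, and $|b|$ takes all values in $[0,\infty)$.

Given points $a,a'$ of a half-size ball, choose $y$ and $U\in SU(3)$ with $m^{1/3}Ub=a'-a$. We obtain a passage from $a+m^{1/3}Uz$ to $a'+m^{1/3}Uz$ which stays within $C'(|m|^{1/3}+|a'-a|)$ of $a$. It lies in the chart if $m$ is small and $|a'-a|\leq r_0$, for a fixed $r_0>0$.

\step{Changes of chart} Let $\Psi'$ be the frame in a second chart with the same 1-jet at $0$ as $\Psi$. Then $\Psi^{-1}\Psi'$ preserves $dz$, and it tends to the identity on bounded sets as $m\to0$ with bounded distortion. Apply Lemma \ref{lem:interpolate} to $M_q$ and $\Psi^{-1}\Psi'M_q$.

\smallskip
Since $X$ is compact and connected, a bounded number of steps of the last three kinds joins any two frames.
\end{proof}

\subsection{Removing the phase}
Fix a compact interval $I$. A \emph{labelled cycle} $(L,f,\mu,\ell)$ consists of a closed connected oriented 3-manifold $L$, a totally real map $f:L\to X$, a positive volume form $\mu$, and a smooth function $\ell:L\to I$. For a smooth $W:I\to\C^*$, its \emph{$W$-error} is
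\[
\sup_L\left|\frac{f^*\Omega}{W(\ell)\mu}-1\right| .
\]

\begin{lem}\label{lem:step}
There is $\delta_0>0$, depending only on $(X,\Omega)$, with the following property. Suppose $\max|W|\leq2\min|W|$, and suppose a labelled cycle has $W$-error less than $\delta_0$ and satisfies $\int W(\ell)\mu=\int f^*\Omega\neq0$. Then there are homologous labelled cycles $(L',f',\mu',\ell')$ with arbitrarily small $W$-error, and with $\ell'_*\mu'$ arbitrarily close to $\ell_*\mu$ in the weak topology. If $W$ is constant, the error can be made zero.
\end{lem}

\begin{proof}
In this proof $C$ denotes absolute constants, while $\epsilon$ is small depending on all the data.

\step{Concentrating the error} Give $L$ a metric with volume form $\mu$, and let $x_1,\dots,x_J$ be a maximal $20\epsilon$-separated set. Choose charts $\xi_j:B_{50}\to L$ centered at $x_j$, with $\xi_j^*\mu=\epsilon^3dx$, which are asymptotically isometric for the rescaled metric. Using a cutoff in the disjoint balls $\xi_j(B_8)$, change $\ell$ by $O(\epsilon)$ so that it is constant on each $\xi_j(B_6)$. Put $\nu=\lambda W(\ell)\mu$, where the constant $\lambda=1+o(1)$ makes $\int\nu=\int f^*\Omega$. On $B_6$ we have $\xi_j^*\nu=m_j\,dx$ with $m_j$ constant, and $|m_j/m_k|\leq2$.

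Let $\chi_j$ be a partition of unity supported in the $\xi_j(B_{30})$, with bounded rescaled gradients. The numbers $c_j=\int\chi_j(f^*\Omega-\nu)$ sum to zero, and $|c_j|\leq C\delta_0|m_j|$. By Steinitz's lemma \cite{Steinitz}, vectors in $\R^2$ with sum zero can be ordered so that all partial sums have length at most twice the greatest length. After reordering we can therefore write
\[
c_j=S_j-S_{j-1},\qquad |S_j|\leq C\delta_0\min_k|m_k|,\qquad j\in\Z/J .
\]
By adding a small constant to all the $S_j$, we arrange that no $S_j/m_k$ is real.

Let $b_j^\pm$ be standard bump forms of integral one, supported in the unit balls about $(\pm3,0,0)$ in the chart $\xi_j$. The forms
\[
e_j=-\chi_j(f^*\Omega-\nu)+S_jb_j^+-S_{j-1}b_j^-
\]
have integral zero and rescaled norm at most $C\delta_0$. Remark \ref{rk:uniform} gives $v$ with $\|v\|_1\leq C\delta_0$ and
\[
f_v^*\Omega=\nu+\sum_j(S_jb_j^+-S_{j-1}b_j^-).
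\]

Recenter the chart at one of the bumps. The 1-jet of $f\circ\xi_j$ there, with its linear part multiplied by a scalar $1+O(\delta_0)$, gives a frame $\Psi_j^\pm$ of mass $m_j$. Its distortion is bounded independently of $\epsilon$. The map $(\Psi_j^\pm)^{-1}f_v\xi_j$ is $C\delta_0$-close to the inclusion on $B_2$. On $1\leq|x|\leq2$ it pulls back $dz$ to $dx$, and its charge is
\[
q_j^+=\frac{3S_j}{4\pi m_j}\qquad\text{or}\qquad q_j^-=-\frac{3S_{j-1}}{4\pi m_j}.
\]
For small $\delta_0$ we have $|q_j^\pm|<q_0$, and by Lemma \ref{lem:interpolate} we may assume that the map equals $M_{q_j^\pm}$ near $|x|=1$.

\step{Cancelling the charges} We pair the ball of $b_j^+$ with the ball of $b_{j+1}^-$. Write $(\Psi,m,q)$ for the data of the first and $(\Psi',m',q')$ for the data of the second, so that $mq=-m'q'$. Put $\alpha=-q^{1/3}/(q')^{1/3}$. The frame $\Psi''(z)=\Psi(\alpha z)$ has mass $m'$.

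On the first punctured unit ball, redefine the map to be $\Psi\circ M_q$. On the second, use a passage of charge $q'$ from $\Psi'$ to $\Psi''$, continued inward by $\Psi''\circ M_{q'}$. The pullback of $\Omega$ is now $\nu$ on both.

Introduce coordinates $(\tau,u)\in\R\times S^2$, equal to $(|x|^3,x/|x|)$ on the first ball and to $(-|x|^3,-x/|x|)$ on the second. Join the two punctured balls along the sphere $\tau=0$. On both sides $\mu=\frac13\epsilon^3d\tau\wedge dA$, where $dA$ is the area form of $S^2$. Near $\tau=0$ the map is $\Psi(\zeta(\tau)u)$, where $\zeta$ is continuous and non-zero, and
\[
\zeta^3=q+\tau\quad(\tau\geq0),\qquad \zeta^3=q+\frac{m'}{m}\tau\quad(\tau\leq0).
\]
Doing this for all $j$ gives a closed connected oriented manifold $L'$ with a smooth volume form $\mu'$. The homology class is unchanged, by the last condition in the definition of a passage. If $W$ is constant, then $m=m'$ and $\lambda=1$, so the map is smooth and has error zero.

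In general, let $\ell'$ interpolate smoothly between the two constant values of $\ell$ on a short interval $0\leq\tau\leq\tau_0$, and let $\ell'=\ell$ elsewhere. Any map $\Psi(\zeta(\tau)u)$ pulls back $\Omega$ to $\frac13m(\zeta^3)'\,d\tau\wedge dA$. So we redefine $\zeta$ for $\tau\geq0$ by integrating $m(\zeta^3)'=\epsilon^3\lambda W(\ell')$. Beyond $\tau_0$ this shifts $\zeta^3$ by a constant of size $O(\tau_0)$, which we cut off on $\frac14\leq\tau\leq\frac12$. The new map is smooth, with $W$-error $O(\tau_0)+|\lambda-1|$. Taking $\epsilon$ and $\tau_0$ small proves the lemma.
\end{proof}

\begin{prop}\label{prop:immersed}
The class $\gamma$ is represented by a positive immersion of a closed connected 3-manifold.
\end{prop}

\begin{proof}
By Thom's theorem, $\gamma$ is represented by a map $f$ from a closed connected oriented 3-manifold $L_0$. Both $TL_0$ and the $SL(3,\C)$-bundle $f^*TX$ are trivial. So there is a bundle map $TL_0\to f^*TX$ which pulls back $\Omega$ to a positive form. By Gromov's $h$-principle for totally real immersions \cite[\S19.3]{EM}, it is homotopic through totally real bundle maps to the differential of an immersion $f_0$. Then $f_0^*\Omega=e^{i\ell_0}\mu_0$ with $\mu_0>0$ and $\ell_0$ real valued. Let $I$ contain the range of $\ell_0$.

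The entire function $F(\zeta)=\int e^{i\zeta\ell_0}\mu_0$ is positive at $0$ and at $1$. Choose a path $\zeta(s)$, $0\leq s\leq1$, from $1$ to $0$ which avoids its zeros. Take it so close to the real axis that the functions
\[
W_s(y)=\frac{F(1)}{F(\zeta(s))}\,e^{i\zeta(s)y}
\]
satisfy $\max_I|W_s|\leq2\min_I|W_s|$. We have $f_0^*\Omega=W_0(\ell_0)\mu_0$, the function $W_1$ is a positive constant, and $\int W_s(\ell_0)\mu_0=\int_\gamma\Omega$ for all $s$. Choose $0=s_0<\dots<s_K=1$ with $|W_{s_k}/W_{s_{k+1}}-1|<\delta_0/2$.

We claim that for each $k$ there are labelled cycles in $\gamma$ with arbitrarily small $W_{s_k}$-error, and with $\ell_*\mu$ arbitrarily close to $(\ell_0)_*\mu_0$. Given such a cycle for $k$, the constant $c$ defined by $c\int W_{s_{k+1}}(\ell)\mu=\int_\gamma\Omega$ is arbitrarily close to $1$. Lemma \ref{lem:step} with $W=cW_{s_{k+1}}$ then gives the claim for $k+1$. In the last step $W$ is a positive constant and the error is zero.
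\end{proof}

\subsection{Removing double points}
\begin{proof}[Proof of Theorem \ref{thm:positive}]
By Proposition \ref{prop:immersed} and Remark \ref{rk:general}, we have a positive immersion with only transverse double points. Center a unimodular chart at one of them. At small scales each sheet is close to its tangent plane. So by Lemma \ref{lem:interpolate} with charge zero, we may assume that both sheets are linear near the origin. After a change of coordinates in $SL(3,\C)$, they are $\R^3$ and $(B+iI)\R^3$ for a real matrix $B$. Positivity says that $\det(B+iI)$ is real and non-zero. In terms of the elementary symmetric functions of the eigenvalues,
\begin{equation}\label{eq:B}
\sigma_2(B)=1,\qquad \sigma_1(B)\neq\sigma_3(B).
\end{equation}

Every real $3\times3$ matrix can be joined to its companion matrix by a path with constant characteristic polynomial. Indeed, a cyclic matrix is conjugate to its companion under $GL^+(3,\R)$. A non-cyclic one is triangular in some basis, and becomes cyclic when the superdiagonal entries are moved to $1$. Hence the set \eqref{eq:B} has two path components, which contain $\pm I/\sqrt3$.

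Move $B$ to one of these matrices in finitely many small steps. Realize each step by Lemma \ref{lem:interpolate} on a smaller shell in the second sheet. This sheet remains a graph over $i\R^3$ through the origin, so no new double points appear. The two sheets are now $\R^3$ and $e^{\pm i\pi/3}\R^3$ near the origin.

For $\pm c>0$ consider the Harvey-Lawson neck
\[
\{\zeta u:\ u\in S^2,\ \ {\rm Im}\,\zeta^3=c,\ \ 0<\pm\arg\zeta<\pi/3\}.
\]
It is embedded, and $dz$ restricts to a real volume form on it. As $c\to0$ it converges smoothly, away from the origin, to the union of the two sheets. Glue in such a neck at each double point by a cutoff at a fixed small radius. The result is a connected embedded submanifold, oriented by ${\rm Re}\,\Omega$, in the class $\gamma$.

On it, ${\rm Im}\,\Omega$ has integral zero and tends to zero smoothly with $c$. It is supported in a fixed connected domain $A$, the complement in $L$ of finitely many small balls. Lemma \ref{lem:correct} with $e=-i\,{\rm Im}\,\Omega$ removes it by a $C^1$-small change on $A$, which preserves embeddedness.
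\end{proof}

\section{Special Lagrangian spheres in every class}\label{sec:spheres}

\subsection{Analytic germs}

\begin{lem}\label{lem:analytic}
A positive embedding $f$ of a closed connected 3-manifold is a $C^1$ limit of real analytic positive embeddings.
\end{lem}

\begin{proof}
Use analytic metrics on $L$ and $X$. For $f'$ close to $f$ in $C^3$ and $u\in C^{2,1/2}(L)$ of mean zero, consider the form ${\rm Im}\,(f'_{i\nabla u})^*\Omega$. It has integral zero. At $(f,0)$ its linearization in $u$ is $d(\iota_{\nabla u}f^*\Omega)$, an isomorphism onto the $C^{0,1/2}$ forms of integral zero. By the implicit function theorem the form vanishes for some small $u$. If $f'$ is analytic, then so is $u$, as a solution of an analytic elliptic equation.
\end{proof}

Let $\T$ be a thin solid torus $\{|\zeta|\leq r_0\}\times\R/\Z$, with coordinates $\zeta=x_1+ix_2$ and $x_3$. We shrink $r_0$ freely. The next lemma is an analogue, for our equation, of Gromov's weak flexibility lemma \cite{Gromov}.

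\begin{lem}\label{lem:germ}
Let $L\subset X$ be a closed positive submanifold. Let $f_0,f_1:\T\to X$ be analytic embeddings with $f_j^*\Omega=dx$ which agree on the core circle, and suppose $f_0(\T)\subset L$. Then the inclusion of $L$ is homotopic to a positive embedding which equals $f_1\circ f_0^{-1}$ near the core.
\end{lem}

\begin{proof}
Extend $f_0,f_1$ holomorphically. Near the core, $G=f_0^{-1}f_1$ preserves $dz$ and fixes $\{z'=0\}$ pointwise, where $z'=(z_1,z_2)$. Conjugating by the dilations $(z',z_3)\mapsto(sz',z_3)$ joins $G$ to a map $(A(z_3)z',z_3)$ with $\det A=1$. The loop $A$ can be contracted, since $SL(2,\C)$ is simply connected. We obtain a smooth path of embeddings $f_s:\T\to X$ with $f_s^*\Omega=dx$, all equal on the core.

It now suffices to show the following for $|s-s'|\leq\delta$, with $\delta>0$ fixed. For arbitrarily small $\epsilon$, there is a positive map, $C\delta$-close to $f_s$ in $C^1$, which equals $f_{s'}$ for $|\zeta|\leq\epsilon$ and $f_s$ for $|\zeta|\geq2\epsilon$. Indeed, such a map is an embedding of $\T$. If the current embedding of $L$ equals $f_s$ near the core, then for small $\epsilon$ the modified part avoids the rest of $L$. Finitely many steps lead from $f_0$ to $f_1$.

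Write $f_{s'}=(f_s)_v$, where $v$ vanishes on the core and $\|v\|_{C^2}\leq C\delta$. Take $1/\epsilon\in\Z$, and rescale the coordinates by $1/\epsilon$ and $\Omega$ by $\epsilon^{-3}$. Let $\chi$ be a cutoff equal to $1$ for $|\zeta|\leq1$ and to $0$ for $|\zeta|\geq2$. Then $\|\chi v\|_1\leq C\delta$. The error $e=dx-(f_s)_{\chi v}^*\Omega$ is supported in $1\leq|\zeta|\leq2$, and $\|e\|_0\leq C\delta$. By the homotopy formula, $e=d\beta$ with $\beta$ supported in $|\zeta|\leq2$ and $|\beta|\leq C\delta$.

Let $\chi_j(x_3)$ be a standard partition of unity with supports in $|x_3-j|<1$. Then
\[
\int\chi_je=S_j-S_{j-1},\qquad S_j=-\int_{j\leq x_3\leq j+1}d\chi_j\wedge\beta=O(\delta).
\]
Let $b_j$ be standard bump forms of integral one in $\{1<|\zeta|<2,\ j<x_3<j+1\}$. The forms $e_j=\chi_je-S_jb_j+S_{j-1}b_{j-1}$ sum to $e$, have integral zero, and have norm $O(\delta)$. They are supported in translates of $\{1\leq|\zeta|\leq2,\ |x_3|\leq1\}$. Remark \ref{rk:uniform} gives the required map.
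\end{proof}

\subsection{Surgery}

\begin{prop}\label{prop:surgery}
Let $X$ be simply connected, let $L\subset X$ be a closed connected positive submanifold, and let $K\subset L$ be a framed knot. The manifold obtained by surgery on $K$ has a positive embedding in the class $[L]$.
\end{prop}

\begin{proof}
We first move $K$ until it bounds a holomorphic disc, and then perform the surgery along that disc.

By Lemma \ref{lem:analytic} we may assume that $L$ and $K$ are analytic. Choose an analytic parametrization $f_0:\T\to L$ of a neighborhood of $K$ which induces the framing and has $f_0^*\Omega=dx$. Away from $K$, choose a coordinate polydisc with $\Omega=\frac1{4\pi}dy_1\wedge dy_2\wedge dy_3$ which contains the disc $D=\{|y_1|\leq1,\ y_2=y_3=0\}$.

\step{An annulus from $K$ to $\partial D$} Since $X$ is simply connected, there is a map $\Delta:[0,1]\times\R/\Z\to X$ with boundary values $f_0(0,x_3)$ and $(e^{2\pi ix_3},0,0)$. Generically it is an embedding without complex tangent planes, because these occur in real codimension four. By approximation with fixed boundary values, we take it analytic.

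Thicken $\Delta$ along an analytic vector field transverse to $T\Delta+JT\Delta$, and complexify. This gives a holomorphic embedding $\Theta$ of a neighborhood of $[0,1]\times\{0\}\times\R/\Z$ in $\C^2\times\C/\Z$, which extends $\Delta$. After replacing $z_2$ by a multiple of the $z_2$-integral of the Jacobian, we have $\Theta^*\Omega=\frac i2dz$.

By Lemma \ref{lem:germ}, we may assume that near $K$ the submanifold $L$ is parametrized by $\Theta(\zeta,\bar\zeta,x_3)$. This piece meets $\Delta$ only in $K$. By Remark \ref{rk:general} we may then assume $L\cap\Delta=K$. Let $\mathcal E\supset[0,1]$ be a thin open ellipse, symmetric about $\R$, and let $\mathcal U$ be its product with a small disc. Then $\Theta(\mathcal U\times\R/\Z)$ meets $L$ only in $\Theta(\Sigma\times\R/\Z)$, where $\Sigma=\{z_2=\bar z_1\}$. We may change $\Sigma$ on a compact subset of $\mathcal U$, as long as it stays embedded and $\frac i2dz_1\wedge dz_2$ stays positive on it.

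\step{Moving the knot} We make $\Sigma$ pass through $(1,0)$. Let $u_1(z_1)$ be the Riemann map from $\mathcal E$ onto a disc about $0$, with $u_1(0)=0$ and $u_1'(0)=1$. Put $r=u_1(1)>0$ and $u_2=z_2/u_1'(z_1)$, so that $du_1\wedge du_2=dz_1\wedge dz_2$.

The surface $\Sigma$ is the graph $z_2=\partial\varphi/\partial z_1$ with $\varphi=|z_1|^2$. Such a graph is positive whenever $\varphi$ is real and strictly subharmonic. Since $|u_1|^2-|z_1|^2=O(|z_1|^3)$, a cutoff at a small scale changes $\varphi$ to $|u_1|^2$ near $0$. It keeps $\varphi$ strictly subharmonic and creates no critical points. Now $\Sigma=\{u_2=\bar u_1\}$ near the origin, and $u_2\neq0$ at all other points of $\Sigma$.

Let $\epsilon>0$ be small, and put $\xi_0=\sqrt{\epsilon(r+\epsilon)}$. Choose a smooth $\Lambda(t)\geq1$ on $[0,2\xi_0]$ with $t\Lambda(t)\leq r+2\epsilon$, equal to $1$ near both ends and to $(r+\epsilon)/\xi_0$ near $\xi_0$. Replace the disc $|u_1+\epsilon|\leq2\xi_0$ in $\Sigma$ by
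\[
(u_1,u_2)=\big(-\epsilon+\Lambda(|\xi|)\,\xi,\ -\epsilon+\bar\xi/\Lambda(|\xi|)\big),\qquad|\xi|\leq2\xi_0 .
\]
Here $du_1\wedge du_2=d\xi\wedge d\bar\xi$. The new disc has $|u_1|\leq r+3\epsilon$ and $|u_2|\leq\epsilon+2\xi_0$. So for small $\epsilon$ it lies in $\mathcal U$, and it can meet the rest of $\Sigma$ only in the flat part. The identity $(u_1+\epsilon)(u_2+\epsilon)=|\xi|^2$ then shows that the new surface is embedded.

The point $\xi=\xi_0$ maps to $(z_1,z_2)=(1,0)$. Thus $L$ now contains $\partial D$ as a parallel copy of $K$. Near it, $(\xi-\xi_0,x_3)$ are analytic coordinates with $\Omega=dx$ which induce the original framing.

\step{Exchanging the solid torus} By Lemma \ref{lem:germ} we may assume that near $\partial D$, with the same framing, $L$ is parametrized by $(e^{2\pi ix_3},\zeta,e^{-2\pi ix_3}\bar\zeta)$. By Remark \ref{rk:general} we may assume $L\cap D=\partial D$. With $\alpha=2\pi x_3$ and $\zeta=te^{i\beta}$, this piece is
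\begin{equation}\label{eq:torus}
y=\Big(\frac{t}{b(t)}\,e^{i\alpha},\ b(t)\,e^{i\beta},\ t\,e^{-i\alpha-i\beta}\Big)
\end{equation}
with $b(t)=t$. For any positive function $b$ we have $y_1y_2y_3=t^2$. So \eqref{eq:torus} is injective for $t>0$, and it pulls back $\Omega$ to $\frac1{4\pi}d(t^2)\wedge d\beta\wedge d\alpha$.

Change $b$ on a short interval $(0,t_0]$, keeping $t\leq b(t)\leq\sqrt{t_0}$, so that it is a positive constant near $t=0$. Then \eqref{eq:torus} extends over $t=0$ to a positive embedded solid torus, with smooth coordinates $(te^{i\alpha},\beta)$. Its meridian is the framing curve $\zeta={\rm const}$. It lies within $2\sqrt{t_0}$ of $D$, so for small $t_0$ it avoids the rest of $L$. The change takes place inside a polydisc, so the homology class is preserved.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Theorem \ref{thm:positive} gives a closed connected positive submanifold $L$ in the class $\gamma$. By the Lickorish-Wallace theorem \cite{Lickorish}, any two closed connected oriented 3-manifolds are related by finitely many surgeries on framed knots. So if $X$ is simply connected, Proposition \ref{prop:surgery} lets us prescribe the diffeomorphism type of $L$. By Lemma \ref{lem:analytic} we take $L$ analytic.

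Choose an analytic metric on $L$ with volume form $\Omega|_L$. Bryant \cite{Bryant} proved that every closed oriented real analytic Riemannian 3-manifold embeds isometrically as a special Lagrangian in a non-compact K\"ahler Ricci-flat Calabi-Yau threefold, as the fixed locus of an antiholomorphic isometric involution. The identity of $L$ extends to a biholomorphism between neighborhoods of $L$ in that threefold and in $X$. It matches the holomorphic volume forms, since they agree on $L$. We obtain a K\"ahler metric $\omega_L$ near $L\subset X$ with $\omega_L|_L=0$ and $|\Omega|_{\omega_L}$ constant.

On a Stein tubular neighborhood $\omega_L$ is exact, so $\omega_L=\ddb\rho$ with $\rho$ analytic. Average $\rho$ under the involution, and subtract the real part of the holomorphic extension of $\rho|_L$. Then \eqref{eq:rho} holds. Proposition \ref{prop:glue} gives a Chern-Ricci flat metric $\omega$ in the class of $\omega_0$ which is a constant multiple of $\omega_L$ near $L$. Thus $L$ is special Lagrangian for $\omega$, and if $L=S^3$ it is rigid by McLean's theorem. \qed

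\section{Relation to conifold transitions}\label{sec:conifold}

We now prove Theorem \ref{thm:conifold}. As in \cite{CGPY,FLY}, the $X_t$ are the fibers of a family $t:\mathcal X\to\{|t|<1\}$ with central fiber $\underline Y$, which near each node is isomorphic to the family $V_t$.

\subsection{Coordinates at the nodes}
The bundle $K_{\mathcal X}$ is trivial on $\underline Y$, and $H^1(\underline Y,\mathcal O)\subset H^1(Y,\mathcal O)=0$. So after shrinking the base, there is a holomorphic volume form $\mathcal V$ on $\mathcal X$. We take $\Omega_t=\mathcal V/dt$. Vey's isochore Morse lemma \cite{Vey} states that at a non-degenerate critical point of $t$ there are holomorphic coordinates with
\[
t=\sum z_j^2,\qquad \mathcal V=c(t)\,dz_1\wedge\dots\wedge dz_4 .
\]
We use these coordinates at each node. On $V_t$ the form $\Omega_t$ is then a constant multiple of $dz_1\wedge dz_2\wedge dz_3/z_4$. Hence $\Omega_t$ has constant phase on $L_t=t^{1/2}S^3$, and constant norm for $\omega_{co,t}$.

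The potential of $\omega_{co,t}$ is a smooth function of $\|z\|^2$, and $\|z\|^2$ attains its minimum on $L_t$. After subtracting a constant, the potential satisfies \eqref{eq:rho}. So $L_t$ is a rigid special Lagrangian for any metric which is a constant multiple of $\omega_{co,t}$ near it.

\subsection{The two metrics}
Let $\omega_t$ be the Fu-Li-Yau metric built from these coordinates. Part (b) is Proposition \ref{prop:glue}, applied to $\omega_t$ and the union of the vanishing cycles. Here we scale the model metrics so that $\Omega_t$ has the same norm at all the nodes.

For part (a), put $r=\|z\|^{2/3}$. Near each node there is $\lambda>0$ such that
\begin{equation}\label{eq:FLY}
|\nabla^k(\omega_t-\lambda\omega_{co,t})|_{\omega_{co,t}}\leq C_k|t|^{2/3}r^{-k},\qquad k\geq0;
\end{equation}
see \cite[Lemma 6.6]{CPY} and \cite[\S4]{CGPY}. Transport $|t|^{-2/3}\omega_t$ by $z\mapsto t^{-1/2}z$ to a metric $\check\omega_t$ on $U=V_1\cap\{\|z\|^2<4\}$. By \eqref{eq:FLY}, the closed forms $|t|^{-2/3}(\check\omega_t^2-\lambda^2\omega_{co,1}^2)$ are bounded, hence relatively compact, in $C^\infty(U)$.

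Since $U$ is Stein and retracts to $S^3$, the operator $\ddb$ maps real $(1,1)$-forms onto closed real $(2,2)$-forms. Compact sets lift under surjections of Fr\'echet spaces. Therefore
\[
\check\omega_t^2-\lambda^2\omega_{co,1}^2=\ddb\psi_t,\qquad \psi_t=O(|t|^{2/3})\ \text{ in }C^\infty(U).
\]
Let $\chi$ be a cutoff equal to $1$ for $\|z\|^2\leq2$ and to $0$ for $\|z\|^2\geq3$. For small $t$ the form $\check\omega_t^2-\ddb(\chi\psi_t)$ is positive. We scale its root back to $X_t$ at each node, and keep $\omega_t$ elsewhere. The resulting metric lies in the class of $\omega_t$, satisfies \eqref{eq:FLY} with new constants, and equals $\lambda\omega_{co,t}$ for $\|z\|^2\leq2|t|$. This proves (a). \qed

\end{document}
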